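\documentclass[12pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,palatino}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\HB}{\mathbf{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\Zvv}{\ZM[v,v^{-1}]}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ol}{\overline}

\title{The size of indecomposable Soergel bimodules for Weyl groups}
\author{Claude}
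\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every indecomposable Soergel bimodule for a Weyl group of rank $n$ has rank at most $\exp(O(n^{3/2}\log n))$. The bound coming from Bott-Samelson bimodules is $\exp(O(n^2))$. The new bound therefore also holds for all Kazhdan-Lusztig polynomials evaluated at $1$, and for the lengths of Verma modules. The main tool is an integral projection of the Hecke algebra which has small norm in the Kazhdan-Lusztig basis.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is built around a recursive inequality in the Hecke algebra of the symmetric group, proven in \S\ref{sec:recursion}. It compares the largest Kazhdan-Lusztig basis element for $S_n$ with the largest ones for smaller symmetric groups. Solving the recursion shows that Kazhdan-Lusztig polynomials of Weyl groups are far smaller than their defining recursion suggests: their growth is subexponential in the length of the longest element. We begin with the background and the precise statement.

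\subsection{The growth of Kazhdan-Lusztig polynomials}

To any two elements $x,w$ of a Coxeter group, Kazhdan and Lusztig \cite{KL} attach a polynomial $P_{x,w}$, whose coefficients are known to be non-negative \cite{EW}. Set
\[ \rk(w) = \sum_{x} P_{x,w}(1). \]
For universal Coxeter groups these polynomials were computed by Dyer \cite{Dyer}, and Elias and Libedinsky \cite{EL} lifted his formula to an explicit construction of all the indecomposable Soergel bimodules. They phrase the basic problem of the subject as that of finding how big the indecomposable objects are.

For Weyl groups nothing so explicit is available. Polo \cite{Polo} showed that every polynomial with non-negative integer coefficients and constant term $1$ is a KL polynomial for some symmetric group. Even the order of magnitude, in characteristic zero, has been unclear.

\begin{question} \label{q1} How large can $P_{x,w}(1)$ and $\rk(w)$ be in a Weyl group of rank $n$? \end{question}

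The defining recursion and positivity give $\rk(w) \le 2^{\ell(w)}$, which for $S_n$ is $2^{\binom n2}$ in the worst case. Brenti \cite{Brenti} bounded the coefficient of a fixed power of $q$ by a polynomial in $\ell(w)-\ell(x)$. We know of no earlier bound of the form $\exp(o(n^2))$ for all the coefficients.

In the other direction, $\rk(w_0)=n!$ for the longest element of $S_n$. Goertzen, Lacabanne, Tubbenhauer and Vaz \cite{GLTV} recently proved that even the $\mu$-coefficients grow at least exponentially in $n$. The computations in \cite{LTV}, which reach $S_{11}$, point to superexponential growth of the polynomials. Our main result rules out growth like $\exp(cn^2)$.

\begin{thm} \label{thm:main} There is an absolute constant $C$ such that, for every Weyl group $W$ of rank $n \ge 1$ and every $w \in W$,
\[ \sum_{x \in W} P_{x,w}(1) \le \exp\big(C\, n^{3/2} \log (2n)\big). \]
\end{thm}

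The constant we obtain is enormous, and we do not know whether the exponent $3/2$ is optimal.

\subsection{Soergel bimodules}

In characteristic zero, $\rk(w)$ is the rank of the indecomposable Soergel bimodule $B_w$ as a one-sided module over the polynomial ring \cite{Soe,EW}. For a Weyl group it is also the total dimension of the rational intersection cohomology of the Schubert variety of $w$. The bound $2^{\ell(w)}$ merely records that $B_w$ is a summand of a Bott-Samelson bimodule.

That bound can be attained. In a universal Coxeter group it is attained whenever the reduced expression has no consecutive subword $sts$ \cite{Dyer,EL}. In $S_n$ it is attained exactly by the $321$-hexagon-avoiding permutations \cite{BW}. Theorem \ref{thm:main} says that for long elements of a Weyl group the opposite happens, and $B_w$ is a minute part of the Bott-Samelson bimodule.

\begin{example} Let $w \in S_{2k}$ exchange the first $k$ letters with the last $k$ letters, preserving the order within each group. It has length $k^2$, and no braid move $sts=tst$ applies to any of its reduced expressions. Nevertheless, of the $2^{k^2}$ basis vectors of its Bott-Samelson bimodule, only $\exp(O(k^{3/2}\log k))$ are needed for $B_w$. \end{example}

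Many other quantities are controlled by KL polynomials.

\begin{cor} \label{cor:main} For a complex semisimple Lie algebra of rank $n$ with Weyl group $W$, each of the following is at most $\exp(O(n^{3/2}\log(2n)))$.
\begin{enumerate}
\item The length of any Verma module.
\item The dimension of the basic algebra of the principal block of category $\mathcal{O}$.
\item The number of indecomposable summands of $B_x \otimes B_y$, for any $x,y \in W$.
\item The coefficient $\mu(x,y)$, for any $x,y \in W$.
\end{enumerate}
\end{cor}

\subsection{Techniques}

Everything reduces to the symmetric group, and apart from standard positivity theorems the argument takes place inside the Hecke algebra.

In \S\ref{sec:norms} we show that permutations with long decreasing subsequences are cheap. A decreasing subsequence behaves like a single thick strand, and crossing a thick strand costs a factor linear in its thickness, rather than exponential. This is the mechanism behind Zelevinsky's resolutions \cite{Zel}, singular Soergel bimodules \cite{Wil} and Rickard complexes \cite{CR}. By the KL inversion formula, permutations with long increasing subsequences are cheap in a dual sense: they occur with small multiplicity. A partition of $n$ is covered by $\sqrt n$ rows and $\sqrt n$ columns, and this is where the exponent $3/2$ comes from. The same observation, familiar from the hook Schur-Weyl duality of Berele and Regev \cite{BR}, bounds the bar involution.

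None of this bounds $\rk(w)$ when $w$ has few long decreasing subsequences, as in the example above. In \S\ref{sec:recursion} we cut the KL basis into three ranges, called thin, intermediate and thick. For thin $w$ we construct a small element which agrees with $b_w$ in the thin range. The error in the intermediate range is bounded by induction on $n$, with a definite gain. The error in the thick range is recovered from the self-duality of $b_w$. Both ends are handled by a single projection, built from a two-sided version of the hybrid bases of Geck \cite{GeckInd} and Grojnowski-Haiman \cite{GH}.

\section{Two norms on the Hecke algebra} \label{sec:norms}

\subsection{Definitions} \label{subsec:definitions}

Until \S\ref{subsec:mainthm} we work with $W=S_n$ for $n \ge 2$, with simple reflections $S=\{s_1,\ldots,s_{n-1}\}$. All constants implied by $O(\cdot)$ are absolute, and we abbreviate
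\[ \Lambda = n^{3/2}\log n. \]

The Hecke algebra $\HB$ over $\Zvv$ has standard basis $\{H_x\}$, with $(H_s+v)(H_s-v^{-1})=0$. We write $H_i$ for $H_{s_i}$. The bar involution sends $v \mapsto v^{-1}$ and $H_x \mapsto H_{x^{-1}}^{-1}$. It fixes the KL basis
\[ b_w = \sum_{x \le w} h_{x,w} H_x, \qquad h_{x,w} = v^{\ell(w)-\ell(x)}P_{x,w}(v^{-2}). \]
Both bases span the same $\ZM[v]$-lattice $\LC$, and $b_w \equiv H_w$ modulo $v\LC$.

For $K \subset S$ we have the parabolic subgroup $W_K$, its longest element $w_K$, and its Hecke algebra $\HB_K$. The \emph{blocks} of $K$ are the orbits of $W_K$ on $\{1,\ldots,n\}$. Put $b_K=b_{w_K}=\sum_{u \in W_K} v^{\ell(w_K)-\ell(u)}H_u$, and let $\pi_K$ be the product of the balanced quantum factorials of the block sizes.

Call $f \in \HB$ \emph{$K$-symmetric} if $H_sf=v^{-1}f$ for all $s \in K$. Equivalently, $f$ is a combination of those $b_y$ with $sy<y$ for all $s \in K$. In that case $b_Kf=\pi_Kf$.

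The \emph{shape} $\sh(w)$ will be the transpose of the Robinson-Schensted shape. By Greene's theorem \cite{Greene}, the number of boxes in its first $r$ rows (resp. columns) is the largest size of a union of $r$ decreasing (resp. increasing) subsequences of $w$. Thus $\sh(w^{-1})=\sh(w)$, the shape of $w_0w$ is the transpose of $\sh(w)$, and the rows of $\sh(w_K)$ are the block sizes of $K$.

We say that $b_z$ \emph{occurs} in $f$ if its coefficient in $f$ is nonzero. We will use four standard facts.

\smallskip\noindent
(F1) \emph{Positivity.} The $h_{x,w}$ and the structure constants of the KL basis have non-negative coefficients. More generally, if $K \subset K'$ and $b_y$ is $K$-symmetric, then $\pi_K^{-1}b_{K'}b_y$ is a $\ZM_{\ge 0}[v,v^{-1}]$-combination of KL basis elements. This follows from the decomposition theorem on partial flag varieties, or from \cite{Wil} and \cite{EW}.

\smallskip\noindent
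(F2) \emph{Inversion} \cite[Theorem 3.1]{KL}. Define a $\Zvv$-bilinear form on $\HB$ by $(H_x,H_{w_0y})=(-1)^{\ell(x)}\delta_{x,y}$. Then $(b_x,b_{w_0y})=(-1)^{\ell(x)}\delta_{x,y}$.

\smallskip\noindent
(F3) \emph{Characters} \cite[Chapters 7--10]{GP}. For $I \subset S$, the algebra $\HB_I$ is split semisimple over $\QM(v)$. Its irreducible characters $\chi_\nu$ and primitive central idempotents $e_\nu$ are indexed by tuples $\nu$ of partitions, one for each block of $I$. One-row partitions correspond to $H_s \mapsto v^{-1}$. The trace $\tau(H_x)=\delta_{x,1}$ satisfies $\tau(H_xH_y)=\delta_{xy,1}$ and $\tau=\sum_\nu \chi_\nu/c_\nu$. Here $c_\nu$ is a power of $v$ times the product of the quantum hook lengths of $\nu$. For $g \in \HB_I$,
\begin{equation} \label{eq:schur}
c_\nu e_\nu = \sum_{a \in W_I} \chi_\nu(H_{a^{-1}})H_a, \qquad \sum_{a \in W_I} H_a\, g\, H_{a^{-1}} = \sum_\nu c_\nu \chi_\nu(g) e_\nu.
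\end{equation}
By the quantum hook formula, $[n]!/c_\nu$ and $[n]!/\pi_K$ are Laurent polynomials with non-negative coefficients, whose sum is at most $n!$.

\smallskip\noindent
(F4) \emph{Cells} (see \cite{GeckMurphy}). For a partition $\mu$ of $n$, the $b_z$ with $\sh(z) \trianglerighteq \mu$ span a two-sided ideal. Over $\QM(v)$ this ideal is generated by the $e_\lambda$ with $\lambda \trianglerighteq \mu$. If $\sh(z) \trianglerighteq \sh(w_K)$, then $b_z$ occurs in $b_a b_K b_{a'}$ for some $a,a' \in W$.

\begin{defn} For $c \in \QM[v,v^{-1}]$, let $|c|$ be the sum of the absolute values of its coefficients. For $f=\sum a_xH_x=\sum c_wb_w$, set
\[ |f| = \sum_x |a_x|, \qquad \|f\| = \sum_w |c_w| \rk(w). \]
Let $M_n$ be the maximum of $\rk(w)$, and $Z_n$ the maximum of $\|H_w\|$, over all $w \in S_n$. We put $M_0=M_1=Z_1=1$. \end{defn}

Both norms are compatible with the inclusions $\HB_K \subset \HB$, so $M_n$ is non-decreasing in $n$. Note that $|b_w|=\|b_w\|=\rk(w)$, and that $|f| \le \|f\|$. The norm $\|\cdot\|$ is preserved by the bar involution, and by the antiinvolution $\iota$ sending $H_x \mapsto H_{x^{-1}}$.

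\begin{lemma} \label{lem:basic}
\begin{enumerate}
\item One has $\|fg\| \le \|f\|\,\|g\|$.
\item If $b_z$ occurs in $b_{x_1}\cdots b_{x_k}$, then $\rk(z) \le \rk(x_1)\cdots\rk(x_k)$. This applies whenever $z=x_1\cdots x_k$ with lengths adding.
\item The coefficient $c$ of $b_z$ in $f$ satisfies $|c| \le |f|\rk(w_0z)$. In particular, $Z_n \le n!\,M_n^2$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\epsilon \colon \HB \to \ZM$ be the ring homomorphism with $v \mapsto 1$ and $H_x \mapsto 1$. Then $\epsilon(b_w)=\rk(w)$. Hence $\|f\|=\epsilon(f)$ whenever $f$ has non-negative coefficients in the KL basis. By (F1), $\|b_{x_1}\cdots b_{x_k}\|=\prod \rk(x_i)$, which gives (1) and (2). For (3), observe that $c=\pm(f,b_{w_0z})$ by (F2). \end{proof}

We will need to clear denominators, and this is inexpensive.

\begin{lemma} \label{lem:divide} Let $c$ be a Laurent polynomial whose exponents lie in an interval of length $D$, and let $\varphi$ be a product of $k$ nonzero quantum numbers. Then $|c| \le (2D+2)^k |\varphi c|$. \end{lemma}

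\begin{proof} Up to a unit, $\varphi^{-1}=\prod_{i=1}^k (1-v^2)/(1-v^{2h_i})$. The terms of degree at most $D$ in this power series have total norm at most $2^k(D+1)^k$. Only these terms are needed to recover $c$ from $\varphi c$. \end{proof}

\subsection{Products of standard elements} \label{subsec:standard}

Expanding a product $H_xH_y$ one generator at a time only gives $|H_xH_y| \le 3^{\ell(x)}$. In fact there is a great deal of cancellation.

\begin{prop} \label{prop:standard} Let $\beta$ be a product of $k \ge 1$ elements of the form $H_w^{\pm 1}$. Then $|\chi_\lambda(\beta)| \le e^{O(k\Lambda)}$ for every partition $\lambda$ of $n$, and $|\beta| \le e^{O(k\Lambda)}$. \end{prop}

\begin{proof} Take a parabolic subalgebra with $d$ blocks, and a one-dimensional module on which the generators of each block act either by $v^{-1}$ or by $-v$. The induced module has a basis indexed by words $\mathbf{a}=a_1\ldots a_n$ in $d$ letters, with prescribed content. If $a_i=a_{i+1}$, then $H_i$ multiplies $\mathbf{a}$ by $v^{-1}$ or $-v$. Otherwise
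\[ H_i \mathbf{a} = \begin{cases} s_i\mathbf{a} & \text{if } a_i<a_{i+1}, \\ s_i\mathbf{a}+(v^{-1}-v)\mathbf{a} & \text{if } a_i>a_{i+1}. \end{cases} \]
Give this module the norm $|\cdot|$ attached to its basis.

Apply a cycle $H_jH_{j+1}\cdots H_l$ to $\mathbf{a}$, one factor at a time. Follow the letter which is in position $i+1$ just before $H_i$ is applied. It increases strictly whenever we choose the term $(v^{-1}-v)\mathbf{a}$, and is otherwise unchanged. So this term is chosen fewer than $d$ times, and the cycle has operator norm at most $\sum_{i<d}(2n)^i \le (2n)^d$. The same holds for $H_j^{-1}H_{j+1}^{-1}\cdots H_l^{-1}$, with the letter decreasing instead.

Each $H_w$ is a product of at most $n$ cycles of the first kind. Each $H_w^{-1}=\ol{H_{w^{-1}}}$ is a product of at most $n$ cycles of the second kind. The trace of $\beta$ on the induced module thus has norm at most $n!\,(2n)^{dnk}$.

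Let $\delta \le \sqrt n$ be the number of diagonal boxes of $\lambda$. Giambelli's formula writes the Schur function $s_\lambda$ as a $\delta \times \delta$ determinant of hook Schur functions. Each hook is an alternating sum of at most $n$ products $h_ae_b$ \cite[I.3, Example 9]{Mac}. Therefore $\chi_\lambda$ is a signed sum of at most $\delta!\,n^\delta$ characters of induced modules as above, each with $d \le 2\sqrt n$. This proves the first bound.

The coefficient of $H_z$ in $\beta$ is $\tau(\beta H_{z^{-1}})$, and its exponents lie in an interval of length $O(kn^2)$. By (F3) and the first bound, $[n]!\,\tau(\beta H_{z^{-1}})$ has norm $e^{O(k\Lambda)}$. Lemma \ref{lem:divide} removes the factor $[n]!$, and we sum over $z$. \end{proof}

In particular,
\begin{equation} \label{eq:bar} |\ol f| \le e^{O(\Lambda)}|f| \qquad \text{for all } f \in \HB. \end{equation}

\subsection{Thick strands} \label{subsec:thick}

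\begin{claim} \label{claim:crossing} If $f$ is $\{s_1,\ldots,s_{a-1}\}$-symmetric, then
\[ \|H_1H_2\cdots H_a\, f\| \le (2a+1)\|f\|. \]
The same holds with all indices shifted. \end{claim}

\begin{proof} Consider the elements
\[ \sigma=\sum_{j=0}^{a} v^{a-j}H_{a-j+1}\cdots H_a, \qquad \sigma'=\sum_{j=0}^{a-1} v^{a-1-j}H_{a-j+1}\cdots H_a, \]
where the product is empty for $j=0$. Then $H_1\cdots H_a=\sigma-v\sigma'$.

Let $K=\{s_1,\ldots,s_{a-1}\}$ and $K'=K \cup \{s_a\}$. Since $\sigma$ is a sum over minimal coset representatives, $\sigma b_K=b_{K'}$. If $b_y$ is $K$-symmetric, then $\sigma b_y=\pi_K^{-1}b_{K'}b_y$ is positive by (F1). Hence $\|\sigma b_y\|=\epsilon(\sigma b_y)=(a+1)\rk(y)$. The same argument with $s_1$ omitted gives $\|\sigma' b_y\|=a\rk(y)$. Finally, $f$ is a combination of such $b_y$. \end{proof}

\begin{defn} A subset $K \subset S$ has \emph{type $(R,t)$} if the letters $1,\ldots,n-t$ form a union of at most $R$ blocks of $K$, and the last $t$ letters are singleton blocks. We call the first group of blocks the \emph{thick strands}, and the last $t$ letters the \emph{tail}. A \emph{shuffle} is a permutation which is increasing on each thick strand and on the tail. \end{defn}

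\begin{lemma} \label{lem:shuffle} If $K$ has type $(R,t)$ and $u$ is a shuffle, then
\[ \rk(uw_K) \le \|H_ub_K\| \le n!\,(2n+1)^{Rn}. \] \end{lemma}

\begin{proof} The coefficient of $b_{uw_K}$ in $H_ub_K$ is $1$, which gives the first inequality. Since $\|b_K\| \le n!$, it remains to show that $\|H_uf\| \le (2n+1)^{Rn}\|f\|$ for every $K$-symmetric $f$.

Let $j=u^{-1}(1)$. It is the first letter of a thick strand or of the tail, so the letters before $j$ form a union of at most $R$ thick strands. We have $H_u=H_{u'}H_1\cdots H_{j-1}$, where $u'$ fixes $1$. Break the cycle $H_1\cdots H_{j-1}$ into one factor for each of these thick strands, and apply the factors to $f$ from right to left.

The factor for a given strand commutes with the generators of the other strands which have yet to be crossed, so Claim \ref{claim:crossing} applies at each step. Thus $f'=H_1\cdots H_{j-1}f$ satisfies $\|f'\| \le (2n+1)^R\|f\|$.

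By the braid relations, $f'$ is symmetric for the thick strands on the letters $2,\ldots,n$ obtained by deleting $j$ and shifting the earlier letters up by one. For these strands $u'$ is a shuffle. Repeating the procedure at most $n$ times proves the claim. \end{proof}

Write $t_R(z)$ for the number of boxes of $\sh(z)$ below row $R$.

\begin{prop} \label{prop:rows} For every $z \in S_n$ and $R \ge 1$,
\[ \rk(z) \le e^{O(Rn\log n)}\, M_{t_R(z)}. \] \end{prop}

\begin{proof} Let $t=t_R(z)$. Let $K$ have type $(R,t)$, with thick strands given by the first $R$ rows of $\sh(z)$. Then $\sh(z) \trianglerighteq \sh(w_K)$. By (F4), $b_z$ occurs in some $b_ab_Kb_{a'}$, and hence in $(b_ab_K)(b_Kb_{a'})$. So it occurs in some $b_xb_y$, where $x$ is maximal in $xW_K$ and $y$ is maximal in $W_Ky$.

Let $S_t$ be the group of permutations of the tail. We can write $x=uw_Kx'$ and $y=y'w_Ku'^{-1}$ with lengths adding, where $u,u'$ are shuffles and $x',y' \in S_t$. By positivity, $b_z$ occurs in $b_{uw_K}b_{x'}b_{y'}b_{w_Ku'^{-1}}$. Expanding the middle product, $b_z$ occurs in $b_{uw_K}\,b_{z'}\,b_{w_Ku'^{-1}}$ for a single $z' \in S_t$. Now apply Lemmas \ref{lem:basic} and \ref{lem:shuffle}. \end{proof}

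When there are thick strands on both sides, we can bound an arbitrary standard element between them.

\begin{prop} \label{prop:twosided} Let $1 \le \Delta \le n/2$. Suppose that $K$ and $K'$ have types $(R,t)$ and $(R,t')$, with $t,t' \le \Delta$. Then for all $g \in \HB$,
\[ \|b_K\, g\, b_{K'}\| \le e^{O(Rn\log n)}\,Z_{2\Delta}\,|g|. \] \end{prop}

\begin{proof} We may assume that $g=H_x$. Write $x=x_1dx_2$ with lengths adding, where $x_1,x_2 \in S_{n-\Delta}$ and $d$ is minimal in its double coset. Both $d$ and $d^{-1}$ are increasing on $\{1,\ldots,n-\Delta\}$, and each sends at most $\Delta$ of these letters outside this set. It follows that $d$ fixes $1,\ldots,n-2\Delta$, so $\|H_d\| \le Z_{2\Delta}$.

The permutation $x_2$ fixes the tail of $K'$. Hence $H_{x_2}b_{K'}$ is a power of $v$ times $H_ub_{K'}$ for some shuffle $u$, and Lemma \ref{lem:shuffle} bounds its norm. Applying $\iota$, the same bound holds for $b_KH_{x_1}$. Multiply the three bounds. \end{proof}

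\section{The recursion} \label{sec:recursion}

\subsection{Thick and thin permutations} \label{subsec:thickthin}

Fix integers $1 \le N \le n$ and $1 \le \Delta \le n/2$, and set
\[ r=\lceil \sqrt n\, \rceil, \qquad R=Nr, \qquad m=\lceil n/N \rceil. \]
Choose $I \subset S$ with $N$ blocks, each of size at most $m$. The \emph{local shape} of $w$ is the $N$-tuple of shapes of the restrictions of the sequence $w(1),\ldots,w(n)$ to the blocks of $I$. Equivalently, it is the tuple of shapes of the components of $a$, where $w=xa$ with $a \in W_I$ and $x$ minimal in $wW_I$.

Let $\BC$ be the set of tuples of partitions, one for each block of $I$, which have a total of at most $\Delta$ boxes below row $r$.

\begin{defn} A permutation $w$ is \emph{thick} if the local shapes of both $w$ and $w^{-1}$ lie in $\BC$. It is \emph{thin} if $w_0w$ is thick. It is \emph{intermediate} if it is neither thick nor thin. \end{defn}

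\begin{lemma} \label{lem:shapes} One has $t_R(w)+t_R(w_0w) \le n$ for all $w$. If $w$ is not thick, then $t_R(w_0w) \le n-\Delta$. If $w$ is not thin, then $t_R(w) \le n-\Delta$. \end{lemma}

\begin{proof} In a partition of size at most $n$, every box below row $r$ lies in one of the first $r$ columns. Since $R \ge r$, no box of $\sh(w)$ is both below row $R$ and to the right of column $R$. This is the first statement.

Suppose that the local shape of $w$ is not in $\BC$. Then the first $r$ columns of its $N$ components contain more than $\Delta$ boxes. By Greene's theorem, $w$ has $R$ increasing subsequences which together cover more than $\Delta$ letters. Hence $t_R(w_0w)<n-\Delta$. If instead the local shape of $w^{-1}$ is not in $\BC$, the same conclusion holds because $\sh(w^{-1})=\sh(w)$. The last statement follows on replacing $w$ by $w_0w$. \end{proof}

Let $V \subset \HB$ be the span of the $b_w$ with $w$ thick. Let $J \subset \HB_I$ be the span of the $b_a$, for those $a \in W_I$ whose local shape is in $\BC$. The set $\BC$ is closed under going up in the dominance order. By (F4), $J$ is therefore a two-sided ideal of $\HB_I$, generated over $\QM(v)$ by the central idempotent $e=\sum_{\nu \in \BC}e_\nu$.

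The left ideal $\HB J$ is spanned by the $b_w$ for which $w$ has local shape in $\BC$ \cite{GeckInd}. Indeed, it is stable under the bar involution, and has basis $\{H_xb_a\}$ with $x$ minimal in $xW_I$ and $b_a \in J$. The usual triangular construction then produces the elements $b_{xa}$ inside it. Using $\iota$ for the other side, we obtain
\begin{equation} \label{eq:V} V = \HB J \cap J\HB. \end{equation}

Let $Z_I$ be the maximum of $\|H_a\|$ over $a \in W_I$. By Lemma \ref{lem:basic},
\begin{equation} \label{eq:ZI} Z_I \le n!\,M_m^{2N}. \end{equation}
The next result says that our two norms are close to each other on $V$.

\begin{prop} \label{prop:compare} Let $f \in V$, and suppose that its coefficients in the KL basis are polynomials in $v$ of degree at most $n^2$. Then
\[ \|f\| \le e^{O(N\Lambda)}\, Z_I^2\, Z_{2\Delta}\, |f|. \] \end{prop}

\begin{proof} By \eqref{eq:V}, $f=\sum_{\nu,\nu' \in \BC} e_\nu f e_{\nu'}$. We will rewrite each idempotent so that it passes through thick strands.

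Fix $\nu \in \BC$. In each block of $I$, take consecutive intervals whose lengths are the first $r$ rows of the corresponding partition, and leave the remaining letters as singletons. This defines a subset $L \subset I$, with at most $R$ chosen intervals and $t \le \Delta$ remaining letters. By Young's rule, $\chi_\nu(b_L)=\kappa\,\pi_L$ for an integer $\kappa \ge 1$.

Moving the remaining letters to the end gives a subset $K$ of type $(R,t)$. Let $u$ be the shuffle which moves them back, so that $uKu^{-1}=L$. For $s \in K$ we have $H_uH_s=H_{us}=H_{usu^{-1}}H_u$, and so $b_L=H_ub_KH_u^{-1}$.

Put $E=c_\nu e_\nu$, a central element of $\HB_I$, and put $\varphi=\kappa\, c_\nu^2\pi_L^2$. Apply the second formula in \eqref{eq:schur} to $g=b_L^2$, and multiply by $E$. This gives two expressions for the same element:
\begin{align*}
\varphi\, e_\nu &= \sum_{a \in W_I} (EH_a)\,(H_ub_K)\; b_K\, H_u^{-1}H_{a^{-1}} \\
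&= \sum_{a \in W_I} H_aH_u\, b_K\; (b_KH_u^{-1})\,(H_{a^{-1}}E).
\end{align*}
Use the first expression for $\nu$ and the second for $\nu'$, marking the data attached to $\nu'$ with primes. We find
\begin{equation} \label{eq:five}
\varphi\varphi'\, e_\nu f e_{\nu'} = \sum_{a,a' \in W_I} (EH_a)(H_ub_K)\,(b_K\, g_{a,a'}\, b_{K'})\,(b_{K'}H_{u'}^{-1})(H_{a'^{-1}}E'),
\end{equation}
where $g_{a,a'}=H_u^{-1}H_{a^{-1}}fH_{a'}H_{u'}$. We bound the five factors in turn.

The first and last factors lie in $\HB_I$. By \eqref{eq:schur} and Proposition \ref{prop:standard}, applied to each block of $I$, they have norm $|\cdot|$ at most $e^{O(\Lambda)}$. So they have norm $\|\cdot\|$ at most $e^{O(\Lambda)}Z_I$.

The second factor has norm $e^{O(N\Lambda)}$ by Lemma \ref{lem:shuffle}. So does the fourth, which is obtained from $H_{u'}b_{K'}$ by applying $\iota$ and the bar involution.

Proposition \ref{prop:standard} gives $|g_{a,a'}| \le e^{O(\Lambda)}|f|$. By Proposition \ref{prop:twosided}, the middle factor has norm at most $e^{O(N\Lambda)}Z_{2\Delta}|f|$.

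By (F3), $([n]!)^4/\varphi$ is a Laurent polynomial with rational coefficients, of norm at most $(n!)^4$. Multiply \eqref{eq:five} by $([n]!)^8/\varphi\varphi'$ and sum over $\nu$ and $\nu'$. There are at most $(n!)^4$ terms in total, so
\[ \big\|([n]!)^8 f\big\| \le e^{O(N\Lambda)}Z_I^2Z_{2\Delta}|f|. \]
Now apply Lemma \ref{lem:divide} to each coefficient of $f$. This costs a further factor $(2n^2+2)^{8n}$, which is absorbed in $e^{O(N\Lambda)}$. \end{proof}

\subsection{An integral projection} \label{subsec:projection}

The map $f \mapsto efe$ projects onto $V$ over $\QM(v)$, but it has denominators. The map which discards the non-thick $b_w$ is integral, but we have no control over its norm. We now construct a projection with neither defect.

For a double coset $\Omega \in W_I \backslash W / W_I$, let $\HB_\Omega$ be the span of the $H_x$ with $x \in \Omega$. The decomposition $\HB=\bigoplus \HB_\Omega$ is one of $\HB_I$-bimodules. Let $\pr_\Omega$ be the projection to $\HB_\Omega$, and set
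\[ k_y=\pr_\Omega(b_y) \qquad \text{for } y \in \Omega. \]
The transition matrices between the three bases $\{H_y\}$, $\{b_y\}$ and $\{k_y\}$ are unitriangular for the Bruhat order. Their $(y,x)$ entries are polynomials in $v$ of degree at most $\ell(x)-\ell(y)$. In particular, the $k_y$ form a $\ZM[v]$-basis of $\LC$.

By \eqref{eq:V}, each $\pr_\Omega$ preserves $V$. So $k_y \in V$ when $y$ is thick, and by unitriangularity these elements form a basis of $V$.

\begin{defn} Let $\Pi \colon \HB \to V$ be the $\Zvv$-linear map which fixes $k_y$ when $y$ is thick, and kills $k_y$ otherwise. \end{defn}

Thus $\Pi$ is the identity on $V$, and $\Pi(\LC) \subset \LC$.

\begin{claim} \label{claim:Pi} For every $x \in W$ one has $|\Pi H_x| \le Z_I^2$. \end{claim}

\begin{proof} Let $\Omega$ be the double coset of $x$, with minimal element $d$. For $f=\sum_{y \in \Omega}c_yk_y$, define $|f|_\Omega=\sum |c_y|\,|k_y|$. Clearly $|\Pi f| \le |f|_\Omega$.

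Let $a \in W_I$ and $y \in \Omega$. The map sending a permutation to the minimal element of its double coset preserves the Bruhat order. So if $b_z$ occurs in $b_ab_y$, then either $z \in \Omega$ or $\pr_\Omega(b_z)=0$. Therefore $b_ak_y=\pr_\Omega(b_ab_y)$ is a non-negative combination of the $k_z$ with $z \in \Omega$. Each $k_z$ has non-negative coefficients in the standard basis, so $|k_z|=\epsilon(k_z)$. We deduce that
\[ |b_ak_y|_\Omega=\epsilon(b_ak_y)=\rk(a)\,|k_y|. \]
The same holds for right multiplication. Hence $|gfg'|_\Omega \le \|g\|\,|f|_\Omega\,\|g'\|$ for all $g,g' \in \HB_I$.

Finally, write $x=ada'$ with $a,a' \in W_I$ and lengths adding. Then $H_x=H_ak_dH_{a'}$, because $k_d=H_d$. \end{proof}

\begin{cor} \label{cor:Pi} There is a number $B$ with $1 \le B \le e^{O(N\Lambda)}M_m^{8N}M_{2\Delta}^2$ such that
\[ \|\Pi f\| \le B\,|f| \quad \text{for all } f \in \HB, \qquad \rk(z) \le B \quad \text{for all thick } z. \] \end{cor}

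\begin{proof} It is enough to prove the first inequality for $f=H_x$. The element $\Pi H_x$ satisfies the hypotheses of Proposition \ref{prop:compare}. Together with Claim \ref{claim:Pi}, this gives $\|\Pi H_x\| \le e^{O(N\Lambda)}Z_I^4Z_{2\Delta}$. Now use \eqref{eq:ZI} and Lemma \ref{lem:basic}(3).

If $z$ is thick, then $\Pi H_z \equiv \Pi b_z=b_z$ modulo $v\LC$. So the coefficient of $b_z$ in $\Pi H_z$ has constant term $1$, and $\rk(z) \le \|\Pi H_z\| \le B$. \end{proof}

\subsection{A recursive inequality} \label{subsec:recursive}

\begin{prop} \label{prop:recursive} For all $1 \le N \le n$ and $1 \le \Delta \le n/2$,
\[ M_n \le e^{O(N\Lambda)}\; M_{\lceil n/N \rceil}^{16N}\; M_{2\Delta}^4\; \max M_tM_{t'}, \]
where the maximum is over all $0 \le t,t' \le n-\Delta$ with $t+t' \le n$. \end{prop}

It is essential that the last factor appears to the first power.

\begin{proof} By Proposition \ref{prop:rows} and Lemma \ref{lem:shapes}, there is a number $A$ with $1 \le A \le e^{O(N\Lambda)}\max M_tM_{t'}$ such that
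\begin{equation} \label{eq:A}
\begin{aligned} \rk(z) &\le A && \text{if $z$ is not thin,} \\ \rk(z)\rk(w_0z) &\le A && \text{if $z$ is intermediate.} \end{aligned}
\end{equation}
So it remains to bound $\rk(w)$ when $w$ is thin.

\emph{The thin range.} The form in (F2) is perfect, so there is a unique $f \in \HB$ with
\[ (f,g)=(b_w,\Pi g) \qquad \text{for all } g \in \HB. \]
By (F2), $(f,H_x)$ is, up to sign, the coefficient of $b_{w_0w}$ in $\Pi H_x$. It lies in $\ZM[v]$ and has norm at most $B$. Hence
\[ f \in \LC, \qquad |f| \le n!\,B. \]
If $y$ is thin, then $\Pi$ fixes $b_{w_0y}$, so $b_y$ has the same coefficient in $f$ as in $b_w$. Therefore
\[ f=b_w+\sum_{z \text{ not thin}} c_zb_z, \qquad c_z \in \ZM[v]. \]
Write the sum as $f_1+f_2$, where $f_1$ collects the intermediate $z$ and $f_2$ collects the thick $z$.

\emph{The intermediate range.} By Lemma \ref{lem:basic}(3), $|c_z| \le |f|\rk(w_0z)$. So \eqref{eq:A} gives
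\[ \|f_1\| \le n!\,A\,|f|. \]

\emph{The thick range.} The element $b_w$ is fixed by the bar involution, so $\ol f-\ol{f_1}=b_w+\ol{f_2}$. Since $\ol{f_2} \in V$, applying $\Pi$ yields
\[ \Pi(\ol f-\ol{f_1})=\Pi b_w+\ol{f_2}. \]
The KL coefficients of $\Pi b_w$ lie in $\ZM[v]$, while those of $\ol{f_2}$ lie in $\ZM[v^{-1}]$. So the terms of $\ol{f_2}$ which involve negative powers of $v$ are exactly the corresponding terms of the left hand side. By Corollary \ref{cor:Pi} and \eqref{eq:bar}, their total contribution to $\|f_2\|$ is at most
\[ B\,|\ol f-\ol{f_1}| \le B\big(e^{O(\Lambda)}+n!\,A\big)|f|. \]

It remains to bound the constant terms $c_z(0)$. Since $b_z \equiv H_z$ modulo $v\LC$, the integer $c_z(0)$ is also the constant term of the coefficient of $H_z$ in $f$. As $\rk(z) \le B$ for thick $z$, the constant terms contribute at most $B|f|$ to $\|f_2\|$.

Altogether,
\[ \rk(w)=|f-f_1-f_2| \le |f|+\|f_1\|+\|f_2\| \le e^{O(\Lambda)}AB\,|f| \le e^{O(\Lambda)}AB^2. \]
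Substituting the bounds for $A$ and $B$ completes the proof. \end{proof}

\subsection{The main theorem} \label{subsec:mainthm}

\begin{thm} \label{thm:Sn} There is a constant $C$ such that $\log M_n \le Cn^{3/2}\log n$ for all $n \ge 1$. \end{thm}

\begin{proof} Fix $\varepsilon=10^{-4}$ and $N=10^{14}$. If $C$ is large enough, the statement holds for all $n \le N$. Let $n>N$, and assume the statement for all smaller values.

Take $\Delta=\lceil \varepsilon n \rceil$, so that $2\Delta \le 3\varepsilon n$ and $\lceil n/N \rceil \le 2n/N$. For $t$ and $t'$ as in Proposition \ref{prop:recursive},
\[ t^{3/2}+t'^{3/2} \le (t+t')(n-\Delta)^{1/2} \le (1-\varepsilon/2)\,n^{3/2}. \]
Since $N$ is fixed, the proposition provides a constant $C_0$, independent of $n$ and $C$, such that
\[ \frac{\log M_n}{n^{3/2}\log n} \le C_0+C\Big(16N(2/N)^{3/2}+4(3\varepsilon)^{3/2}+1-\frac{\varepsilon}{2}\Big). \]
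The first two terms in the bracket are less than $0.05\,\varepsilon$ and $0.21\,\varepsilon$ respectively. So the right hand side is at most $C_0+C(1-\varepsilon/5)$. This is at most $C$, provided that we chose $C \ge 5C_0/\varepsilon$. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] The function $\rk$ is multiplicative over direct products, so we may assume that $W$ is irreducible. The exceptional types can be absorbed into the constant, and type $A$ is Theorem \ref{thm:Sn}.

In the remaining types, view $W$ as a group of signed permutations of $n$ letters, with parabolic subgroup $S_n$. Lemma \ref{lem:basic}(2) holds for $W$ with the same proof. The minimal elements of the double cosets $S_n \backslash W/S_n$ are the signed permutations $d_k$ for $0 \le k \le n$, with $k$ even in type $D$. Here
\[ d_k(i)=-(k+1-i) \quad \text{for } i \le k, \qquad d_k(i)=i \quad \text{for } i>k. \]
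Every $w \in W$ has the form $xd_ky$ with $x,y \in S_n$ and lengths adding, so $\rk(w) \le M_n^2\rk(d_k)$.

The length of $d_k$ is $k(k+1)/2$ in types $B$ and $C$, and $k(k-1)/2$ in type $D$. Let $k=a+b$, with $a$ and $b$ even in type $D$. Let $\rho \in S_k$ be the permutation of length $ab$ which moves the first $a$ letters past the next $b$. Then $d_k=d_b\,\rho\, d_a$, and the lengths add. Hence
\[ \rk(d_k) \le \rk(d_a)\rk(d_b)\,M_k. \]
For $k \ge 4$ we can choose $a,b \le k/2+1$. Since $2\cdot 2^{-3/2}<1$, induction and Theorem \ref{thm:Sn} give $\log\rk(d_k)=O(k^{3/2}\log(2k))$. \end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}] A Weyl group of rank at most $n$ has order $e^{O(n\log(2n))}$, so sums over it do no harm.

By the Kazhdan-Lusztig conjecture in its general form (see \cite{Soe}), the composition multiplicities of a Verma module are values at $1$ of KL polynomials of its integral Weyl group. This group has rank at most $n$, which gives (1). By BGG reciprocity, the dimension in (2) is $\sum_{x}\big(\sum_y P_{x,y}(1)\big)^2$. The number in (3) is at most $\rk(x)\rk(y)$. Finally, $\mu(x,y)$ is a coefficient of a KL polynomial. \end{proof}

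\begin{remark} Theorem \ref{thm:Sn} and the element $w_0$ give
\[ (1-o(1))\,n\log n \le \log M_n \le Cn^{3/2}\log n. \]
The exponent $3/2$ is not imposed by the recursion, which would tolerate any exponent greater than $1$. It comes from Propositions \ref{prop:standard} and \ref{prop:rows}, applied to partitions with about $\sqrt n$ rows and columns. We do not know the true order of growth. \end{remark}

\begin{remark} The proof of Proposition \ref{prop:recursive} uses the inversion formula, and the congruence $b_w \equiv H_w$ modulo $v\LC$. Neither is available for the $p$-canonical basis. For fixed $W$ that basis agrees with the KL basis once $p$ is large, but we make no claim for small $p$. \end{remark}

\begin{question} Does the bound of Theorem \ref{thm:main} hold for the indecomposable objects of the Hecke category in every characteristic? \end{question}

\end{document}
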